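\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.25in]{geometry}
\usepackage{parskip}

\newcommand{\GT}{\widehat{\mathsf{GT}}}
\newcommand{\GTm}{\underline{\GT}}
\newcommand{\M}{\mathsf M}
\newcommand{\hM}{\widehat{\mathsf M}}
\newcommand{\PaB}{\mathsf{PaB}}
\newcommand{\PaRB}{\mathsf{PaRB}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hZ}{\widehat{\mathbb Z}}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\hB}{\widehat{\mathsf B}}
\newcommand{\Br}{\mathsf B}
\newcommand{\hF}{\widehat{\mathsf F}_2}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\inn}{\operatorname{inn}}
\newcommand{\REnd}{\mathbb R\!\operatorname{End}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
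\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[GT Symmetries of the Modular Operad of Surfaces]{Grothendieck--Teichm\"uller Symmetries of the Modular Operad of Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the space of homotopy endomorphisms of the profinite completion of the modular operad of surfaces is the discrete group $\GT\times\Z/2$, and that restriction to genus zero is an equivalence. This extends to all genera a theorem of Robertson and Singh on the cyclic operad of parenthesised ribbon braids, and corrects it by the factor $\Z/2$. The main step shows that the higher-genus Grothendieck--Teichm\"uller group of Nakamura and Schneps is the whole of $\GT$. We also prove that the profinite Grothendieck--Teichm\"uller monoid is a group.
\end{abstract}

\maketitle

The geometric \'etale fundamental groups of the moduli stacks $\mathcal M_{g,n}$ are profinite completions of mapping class groups. Gluing of curves assembles them into Grothendieck's Teichm\"uller tower, on which $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts \cite{Gro}. The Grothendieck--Teichm\"uller group $\GT$ of Drinfeld \cite{Dri} is defined using only the genus-zero part of the tower, and it contains the Galois group \cite{Iha}. Two questions arise. Does every symmetry of the genus-zero part extend to higher genus, compatibly with gluing? Does higher genus contribute symmetries of its own?

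In genus zero, gluing is described by an operad. Horel \cite{Hor} identified $\GT$ with the group of homotopy automorphisms of the profinite little disks operad, and Boavida de Brito, Horel and Robertson \cite{BHR} treated the framed version. Robertson and Singh \cite{RS} then studied the cyclic operad $\PaRB^{\mathrm{cyc}}$ of parenthesised ribbon braids, in which all boundary circles play the same role. Their main theorem states that the group of homotopy automorphisms of its profinite completion is again $\GT$.

In higher genus, Hatcher, Lochak and Schneps \cite{HLS} and Nakamura and Schneps \cite{NS} constructed actions which obey the gluing rules, or \emph{lego rules}. To do so they passed to subgroups of $\GT$ defined by additional relations. Boggi \cite{Bog} obtained an outer action of all of $\GT$ on the profinite mapping class groups, and showed that $\GT$ is the automorphism group of the procongruence outer tower. Lochak, Nakamura and Schneps \cite{LNS} gave explicit formulas for an action when there is at most one marked point. They record as open whether the additional relations required by the lego rules define a proper subgroup. Most recently, Basualdo Bonatto and Robertson \cite{BR} constructed a modular operad of surfaces extending $\PaRB^{\mathrm{cyc}}$. They proved that it is determined by its part of genus at most one, and that the Nakamura--Schneps subgroup acts faithfully on its completion.

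We determine all the homotopy symmetries of this operad. Write $\hM$ for its profinite completion and $\hM_{\leq h}$ for the part of genus at most $h$, so that $\hM_{\leq0}=\widehat{\PaRB}{}^{\mathrm{cyc}}$ and $\hM_{\leq\infty}=\hM$. The following is Theorem~\ref{thm:main}.

\begin{thm*}
For every $0\leq h\leq\infty$, restriction to genus zero is a weak equivalence of derived endomorphism spaces, and
\[
\REnd(\hM_{\leq h})\simeq\GT\times\Z/2 .
\]
In particular, this space is homotopy discrete and every homotopy endomorphism is invertible.
\end{thm*}

The factor $\Z/2$ is present already in genus zero, so the theorem of \cite{RS} needs a correction. The extra class inserts a Dehn twist along every gluing circle. It becomes trivial when the cyclic structure is forgotten, and also after rationalisation; see Remark~\ref{rem:correction}.

The extension from genus zero to genus one rests on the following result (Theorem~\ref{thm:NS}), which answers the question recorded in \cite{LNS}.

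\begin{thm*}
Every element of $\GT$ satisfies the relations \textup{(III$'$)} and \textup{(IV)} of Nakamura and Schneps. Hence their subgroup is equal to $\GT$.
\end{thm*}

The proof realises the curve $\mathbb P^1\setminus\{0,\pm1,\infty\}$ as the fixed locus of an involution of $\mathcal M_{0,6}$. One forgetful map exhibits this curve as a double cover of $\mathcal M_{0,4}$, and another as a fibre of $\mathcal M_{0,5}\to\mathcal M_{0,4}$. An element of $\GT$ must respect both descriptions. The use of torsion elements in this subject goes back to Lochak and Schneps \cite{LS}, and hyperelliptic involutions are central to \cite{Bog}. The symmetric loci and coverings that we use are those from which relations for Galois elements were derived in \cite{NS,NT}.

Finally, $\GT$ is defined as the group of invertible elements in a monoid $\GTm$. We show that this last condition is automatic (Theorem~\ref{thm:group}).

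\begin{thm*}
The profinite Grothendieck--Teichm\"uller monoid is a group: $\GTm=\GT$.
\end{thm*}

\subsection*{Organisation of the paper}
Section~\ref{sec:operad} introduces the surface operad and expresses its homotopy endomorphisms in terms of strict ones. Section~\ref{sec:GT} proves that $\GTm$ is a group and classifies the strict endomorphisms in genus zero. Section~\ref{sec:NS} establishes the Nakamura--Schneps relations. In Section~\ref{sec:extension} we show that every strict endomorphism in genus zero has exactly one extension to higher genus. The main theorem is deduced in Section~\ref{sec:main}.

\section{A modular operad of surfaces}\label{sec:operad}

In this section we describe the operad $\M$ and reduce the calculation of its homotopy endomorphisms to a strict problem. Morphisms are composed from right to left, and braids are multiplied in the same order. We write $\inn(u)(\gamma)=u\gamma u^{-1}$.

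\subsection{Modular operads}
A \emph{type} is a pair $(g,I)$, where $g\geq0$, the set $I$ is finite and nonempty, and $(g,|I|)\neq(0,1)$. We also write $(g,n)$ when $|I|=n$. A \emph{modular operad} in groupoids has a groupoid $\mathcal P(g,I)$ for every type. It is equipped with relabellings, a unit of type $(0,2)$, compositions along a pair of labels, and contractions $\xi_{ij}$ whenever at least one label remains. These satisfy the usual axioms \cite{GK}. We refer to compositions and contractions together as \emph{gluing}.

Discarding the types of genus greater than $h$ gives the truncation $\mathcal P_{\leq h}$. For $h=0$ this is a cyclic operad without nullary operations. For each $h$, such objects are the algebras over a coloured operad in sets. They therefore form a model category with entrywise weak equivalences and fibrations \cite{BM}, in which every object is fibrant.

\subsection{Ribbon graphs and surfaces}
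A \emph{graph} will mean a connected trivalent graph with labelled legs and a cyclic order at every vertex. Its genus is its first Betti number, and \emph{edge} means internal edge. In type $(0,2)$ we allow the graph without vertices. A graph with a leg has no nontrivial automorphisms, so we identify isomorphic graphs.

Thicken a graph $G$ to an oriented ribbon surface, and double it along its boundary, leaving the ends of the legs open. The resulting oriented surface $\Sigma_G$ has a front and a back, which meet along the \emph{seams}. Each edge or leg $e$ determines a parametrised circle, whose Dehn twist we denote by $t_e$. If $G$ has a vertex, the edge circles form a pants decomposition.

\begin{definition}
The objects of $\M(g,I)$ are the graphs of genus $g$ with legs labelled by $I$. A morphism $G\to G'$ is an isotopy class of orientation-preserving diffeomorphisms $\Sigma_G\to\Sigma_{G'}$ which respect the boundary labels and parametrisations. Gluing graphs and surfaces makes $\M$ a modular operad.
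\end{definition}

Up to conventions, this is the operad of \cite{BR}. Its genus-zero part is $\PaRB^{\mathrm{cyc}}$; see \cite{BR} and \cite[Section~4.3]{RS}. We recall how the generators correspond.

The twist $\tau$ is the Dehn twist of the annulus. The associator $\alpha\colon(12)3\to1(23)$ preserves the seams and the front. Let $\mu$ and $\mu_{21}$ be the two tripods with legs $0,1,2$. The \emph{flip} $\delta\colon\mu\to\mu_{21}$ preserves the seams and exchanges front and back, except that it is corrected by a positive half twist in a collar of each boundary circle. It is invariant under cyclic permutations of the labels. The braiding $\beta$ is related to it by
\begin{equation}\label{eq:flip}
\beta=\delta\,t_1^{-1}t_2^{-1},\qquad \delta_{21}\delta=t_0t_1t_2,
\end{equation}
where the subscript $21$ exchanges the labels $1$ and $2$.

\subsection{Profinite completion and homotopy endomorphisms}
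Each groupoid $\M(g,I)$ is connected and has finitely many objects. Entrywise completion therefore gives a modular operad $\hM$ in profinite groupoids, with the same objects \cite[Proposition~4.23]{Hor}. Let $|\hM|$ be its underlying operad in groupoids, and set
\[
\REnd(\hM_{\leq h})=\mathbb R\!\operatorname{Map}(\M_{\leq h},|\hM_{\leq h}|).
\]
For $h=0$, the proof of \cite[Proposition~5.7]{RS} identifies this with the derived endomorphism space of the profinite cyclic $\infty$-operad $\mathrm N\widehat{\PaRB}{}^{\mathrm{cyc}}$. The nerve theorem needed for the same comparison in higher genus is proved in \cite{BR}.

Let $\End_0(\hM_{\leq h})$ be the monoid of continuous object-fixing endomorphisms. These are the same as object-fixing maps $\M_{\leq h}\to|\hM_{\leq h}|$. Any such $H$ sends $\tau$ to $\tau^\lambda$ for some $\lambda\in\hZ$. Compatibility with gluing then gives
\begin{equation}\label{eq:twists}
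H(t_e)=t_e^\lambda\qquad\text{for every edge or leg $e$ of every graph.}
\end{equation}

\begin{definition}
Let $\theta_G$ be the product of the twists $t_e$ over the edges of $G$. For $k\in\hZ$ and a morphism $\gamma\colon G\to G'$ of $\hM$, set
\[
\varepsilon^k(\gamma)=\theta_{G'}^{\,k}\,\gamma\,\theta_G^{-k}.
\]
\end{definition}

The functors $\varepsilon^k$ commute with relabelling. They also commute with gluing, because the twist along a newly created edge commutes with the glued morphisms. Thus $\varepsilon^k$ is an object-fixing automorphism of $\hM$. By \eqref{eq:twists},
\begin{equation}\label{eq:semidirect}
H\circ\varepsilon^k=\varepsilon^{\lambda k}\circ H.
\end{equation}

The cofibrant replacement and the normalisation in the next proof follow \cite[Sections~4.4 and~5.2]{RS}.

\begin{prop}\label{prop:strict}
The space $\REnd(\hM_{\leq h})$ is the homotopy quotient of the set $\End_0(\hM_{\leq h})$ by the action of the discrete group $\hZ$ given by $l\cdot H=\varepsilon^{2l}\circ H$. This identification is compatible with truncation.
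\end{prop}

\begin{proof}
We omit $h$ from the notation. Let $\M^c$ have as objects the graphs with a chosen half-edge at each vertex. Its morphisms are pulled back along the map $p\colon\M^c\to\M$ which forgets these choices. Then $p$ is an entrywise equivalence, and the operad of objects of $\M^c$ is free on one generator $\widetilde\mu$ over $\mu$. A trivial fibration is entrywise fully faithful and surjective on objects, so a lift of the generator determines a lift of a map out of $\M^c$. Hence $\M^c$ is cofibrant.

The derived mapping space is therefore the nerve of the groupoid of maps $E\colon\M^c\to|\hM|$ and natural isomorphisms compatible with the operad structure. By freeness, an isomorphism out of $E$ is the same as a morphism $\omega$ with source $E(\widetilde\mu)$.

Let $r$ permute the three labels cyclically, and let $\chi\colon\widetilde\mu\to r\widetilde\mu$ be the morphism over $1_\mu$. The rule $\omega\mapsto r(\omega)E(\chi)$ defines an action of $\Z/3$ on the set of morphisms $E(\widetilde\mu)\to\mu$. This set is an equivariant torsor under $\Aut(\mu)=\hZ^3$, whose coordinates are permuted by $r$. Since $H^1(\Z/3,\hZ^3)=0$, there is a fixed point $\omega$.

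Transporting $E$ along $\omega$, we may assume that $E=p$ on objects and $E(\chi)=1$. Every morphism of $\M^c$ over an identity is a composite of morphisms glued from identities and relabellings of $\chi$. Thus $E=H\circ p$ for a unique $H\in\End_0(\hM)$.

Now let $\omega\in\Aut(\mu)$ define an isomorphism out of $H\circ p$. Its target has the form $H'\circ p$ exactly when $r(\omega)=\omega$, that is, when $\omega=(t_0t_1t_2)^l$ for some $l\in\hZ$. Each edge meets two half-edges, so the component of this isomorphism at $G$ is $\theta_G^{2l}$ times a product of boundary twists. Boundary twists commute with all morphisms. Hence $H'=\varepsilon^{2l}\circ H$.
\end{proof}

\section{The Grothendieck--Teichm\"uller group}\label{sec:GT}

We first recall the monoid $\GTm$ and its action on braid groups. We then prove that it is a group and compute $\End_0(\hM_{\leq0})$.

We will repeatedly use two results of Herfort and Ribes \cite{HR}. In a free profinite product of finitely many groups, every finite subgroup is conjugate into a factor, and the centraliser of a nontrivial element of a factor lies in that factor.

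\subsection{Actions on braid groups}
Let $\sigma_i$ be the Artin generators of $\Br_n$, let $x_{ij}$ be the standard pure braids, and let $\hF$ be the free profinite group on $x,y$.

\begin{definition}[\cite{Dri}]
The monoid $\GTm$ consists of the pairs $F=(\lambda,f)$, with $\lambda=1+2\nu\in1+2\hZ$ and $f\in\hF$, for which
\begin{equation}\label{eq:GTaction}
\beta\longmapsto\beta\,(\beta_{21}\beta)^\nu,\qquad
\alpha\longmapsto\alpha\,f(x_{12},x_{23})
\end{equation}
respects the pentagon and hexagon relations, and so defines an endomorphism of the profinite operad $\widehat{\PaB}$ of parenthesised braids. Multiplication is composition of endomorphisms, and $\GT$ is the group of invertible elements.
\end{definition}

For such a pair, $f$ lies in the closed commutator subgroup and $f(y,x)=f(x,y)^{-1}$; see \cite{Dri,Iha}. In particular, $f(uc,v)=f(u,vc)=f(u,v)$ whenever $c$ commutes with $u$ and $v$.

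Each parenthesisation of $n$ letters gives an endomorphism of $\hB_n$ which preserves underlying permutations. In $\Br_4$, let $\Delta$ be the half twist, and let
\[
z=(\sigma_1\sigma_2)^3,\qquad z'=\Delta z\Delta^{-1}=(\sigma_2\sigma_3)^3.
\]
Write $\phi$ and $\phi'$ for the endomorphisms of $\hB_4$ attached to $((12)3)4$ and $(12)(34)$. We use the standard formulas, recalled for instance in \cite[Section~2]{LNS}:
\begin{gather}
\phi(\sigma_1)=\sigma_1^\lambda,\qquad
\phi(\sigma_2)=f(\sigma_2^2,\sigma_1^2)\,\sigma_2^\lambda\,f(\sigma_1^2,\sigma_2^2),\qquad
\phi(z)=z^\lambda,\label{eq:phi}\\
\phi'=\inn\bigl(f(z,\sigma_3^2)\bigr)\circ\phi,\qquad
\phi'(\sigma_1)=\sigma_1^\lambda,\qquad
\phi'(\sigma_3)=\sigma_3^\lambda,\qquad
\phi'(\Delta)=\Delta^\lambda.\label{eq:phiprime}
\end{gather}
For the last equality, note that $\Delta$ is the product of $\sigma_1\sigma_3$ with the braiding of the blocks $(12)$ and $(34)$, and that these two factors commute. By \eqref{eq:phi}, $\phi$ preserves $\hB_3$. In this notation the pentagon relation reads
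\begin{equation}\label{eq:pentagon}
f(z,z')\,f(\sigma_1^2,\sigma_2^2)\,f(\sigma_3^2,z)=f(\sigma_3^2,\sigma_2^2)\,f(\sigma_1^2,z').
\end{equation}

\subsection{Invertibility}
The second step of the following proof adapts the classical argument that a map of degree one is surjective on fundamental groups.

\begin{thm}\label{thm:group}
Every element of $\GTm$ is invertible.
\end{thm}

\begin{proof}
Let $(\lambda,f)\in\GTm$, and suppose that an odd prime $\ell$ divides $\lambda$. The standard representation $\hB_3\to\mathrm{SL}_2(\mathbb F_\ell)$ sends $\sigma_1$ and $\sigma_2$ to elements of order $\ell$, and sends $z$ to $-1$. By \eqref{eq:phi}, its composite with $\phi$ kills both generators but sends $z$ to $(-1)^\lambda=-1$. This is impossible. Since $\lambda$ is odd, it is a unit.

Identify $\hF$ with the completed pure braid group on three strands modulo its centre, with $x=\sigma_1^2$ and $y=\sigma_2^2$. The elements $x$, $y$ and $(xy)^{-1}$ are conjugate in $\Br_3/\langle z\rangle$, and $\phi$ preserves permutations. Hence $\phi$ sends each of them to an $\hF$-conjugate of its $\lambda$th power.

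Let $U$ be an open subgroup containing $\phi(\hF)$. It corresponds to a finite connected cover $Y$ of $\mathbb P^1\setminus\{0,1,\infty\}$. As $\lambda$ is a unit, the element $\phi(x)^{1/\lambda}$ lies in $U$ and is conjugate to $x$. It is therefore a loop around an unramified puncture $c_0$ of $Y$ over $0$. In the same way we obtain unramified punctures $c_1$ and $c_\infty$ over $1$ and $\infty$. The product of the three images is trivial, so
\[
\lambda\bigl([c_0]+[c_1]+[c_\infty]\bigr)=0\qquad\text{in }H_1(Y;\hZ).
\]
The only relation among the puncture classes is that their total sum vanishes. Thus $Y$ has no other punctures, and the cover has degree one. It follows that $\phi$ is surjective on $\hF$. Since $\hF$ is finitely generated, $\phi$ is an automorphism of it.

This automorphism determines $\lambda$. It determines $f$ up to left multiplication by a power of $y$, and so determines $f$ because $f$ lies in the commutator subgroup. We have embedded the compact monoid $\GTm$ in the profinite group $\Aut(\hF)$. A closed submonoid of a profinite group is a subgroup.
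\end{proof}

\subsection{Maps out of the cyclic operad}
The existence of the maps $H_F$ below is contained in \cite[Lemma~5.3]{RS}. We include the argument, since the same calculation gives the classification.

\begin{prop}\label{prop:genus0}
For $F\in\GT$, the formulas \eqref{eq:GTaction} and $\tau\mapsto\tau^\lambda$ define an element $H_F$ of $\End_0(\hM_{\leq0})$. Every element of this monoid is uniquely of the form $\varepsilon^k\circ H_F$ with $k\in\hZ$. Consequently,
\[
\End_0(\hM_{\leq0})\cong\hZ\rtimes\GT,
\]
where $F$ acts on $\hZ$ by multiplication by $\lambda$.
\end{prop}

\begin{proof}
Let $H\in\End_0(\hM_{\leq0})$, with $H(\tau)=\tau^\lambda$. Cyclic invariance of the flip forces $H(\delta)=\delta(t_0t_1t_2)^\nu$ for some $\nu\in\hZ$. By \eqref{eq:flip} and \eqref{eq:twists}, we obtain $\lambda=1+2\nu$ and $H(\beta)=\beta(\beta_{21}\beta)^\nu$.

Let $x$ be the edge twist of the tree $(12)3$, and let $y$ be the edge twist of $1(23)$ transported along $\alpha$. Thus $x=x_{12}t_1t_2$ and $y=x_{23}t_2t_3$. The automorphism group of $(12)3$ is the product of the free group on $x,y$ and the free abelian group on $t_0,\dots,t_3$. Write $H(\alpha)=\alpha u$.

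The cyclic permutation $r$ of the four labels exchanges the two trees and sends $\alpha$ to $\alpha^{-1}$. The equation $H(r\alpha)=rH(\alpha)$ is therefore equivalent to
\begin{equation}\label{eq:rotation}
u^*=u^{-1},
\end{equation}
where $*$ exchanges $x$ and $y$ and permutes the $t_i$ cyclically. Abelianising \eqref{eq:rotation} shows that
\[
u=y^k f(x,y)\,x^{-k}\,(t_0t_1^{-1}t_2t_3^{-1})^c
\]
for unique $k,c\in\hZ$ and a unique $f$ in the closed commutator subgroup. Since $\varepsilon^k(\alpha u')=\alpha y^ku'x^{-k}$, we may replace $H$ by $\varepsilon^{-k}\circ H$ and assume that $k=0$.

Apply $H$ to the pentagon, and take the linking number of the first and fourth strands. An associator involving all four strands contributes $c$, and the others contribute $0$. One side of the pentagon contains two such associators and the other contains one. Hence $c=0$. Now $H(\alpha)=\alpha f(x_{12},x_{23})$, so $H$ restricts to an endomorphism of $\widehat{\PaB}$. Thus $(\lambda,f)\in\GTm=\GT$, and $H$ is given on generators by the stated formulas.

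Conversely, let $F\in\GT$. The operad $\PaRB$ is generated by $\tau,\beta,\alpha$, subject to the pentagon, the hexagons, and the relation $t_0=\beta_{21}\beta\,t_1t_2$; see \cite[Section~4.2]{RS}. The formulas respect these relations, so they define an operad map $H_F$.

Consider the morphisms on which $H_F$ commutes with all permutations of the labels. They are closed under inverses, relabelling, and both kinds of composition. It therefore suffices to treat $\tau$, $\delta$ and $\alpha$. For each of them it suffices to check the powers of the cyclic permutation, since these represent the cosets of the subgroup fixing $0$. The check is immediate for $\tau$. For $\delta$ it follows from $H_F(\delta)=\delta(t_0t_1t_2)^\nu$. For $\alpha$ it is \eqref{eq:rotation}, which holds because $f(y,x)=f(x,y)^{-1}$.

The description of the multiplication follows from \eqref{eq:semidirect}.
\end{proof}

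\section{The Nakamura--Schneps relations}\label{sec:NS}

Fix $F=(\lambda,f)\in\GT$. By \cite{LS}, there is a unique $\mathsf g\in\hF$ such that
\[
f(x,y)=\mathsf g(y,x)^{-1}\mathsf g(x,y).
\]
Since $f$ lies in the commutator subgroup, $\mathsf g$ is congruent to $(xy)^\rho$ modulo commutators for some $\rho\in\hZ$. This is the Kummer cocycle denoted $\rho_2(F)$ in \cite{NS}. Let
\[
A=\langle s,t\mid stst=tsts\rangle,
\]
and note that $(st)^2$ is central in $A$. The goal of this section is the following theorem.

\begin{thm}\label{thm:NS}
Every $F\in\GT$ satisfies
\begin{align}
f(\sigma_1\sigma_3,\sigma_2^2)&=\mathsf g(z,z')\,f(\sigma_1^2,\sigma_2^2)\,f(\sigma_3^2,z)
&&\text{in }\hB_4/\overline{\langle\Delta^2\rangle},\label{eq:III}\\
f(s,t^2)&=t^{4\rho}\,f(s^2,t)\,s^{4\rho}\,(st)^{-4\rho}
&&\text{in }\widehat A.\label{eq:IV}
\end{align}
\end{thm}

In the mapping class group of the five-pointed sphere, $z$ and $z'$ are the twists usually written $x_{45}$ and $x_{51}$. Thus \eqref{eq:III} is relation (III$'$) of \cite{NS}. Substituting $s=\sigma_1$ and $t=\sigma_2^2$ in \eqref{eq:IV} gives their relation (IV):
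\[
f(\sigma_1,\sigma_2^4)=\sigma_2^{8\rho}\,f(\sigma_1^2,\sigma_2^2)\,\sigma_1^{4\rho}\,(\sigma_1\sigma_2)^{-6\rho}.
\]
These are the two relations which define the Nakamura--Schneps subgroup.

\subsection{Actions on marked spheres}
For a finite subset $I\subset\mathbb P^1(\mathbb C)$ with $|I|\geq4$, let $\Gamma_{[I]}$ be the mapping class group of $(\mathbb P^1,I)$. Its pure subgroup is $\Gamma_I=\pi_1(\mathcal M_{0,I})$. A M\"obius transformation preserving $I$ defines an element of $\Gamma_{[I]}$.

Choose a tree with legs $I$ and identify its surface, with the boundary capped off, with $(\mathbb P^1,I)$. Since $H_F$ commutes with relabelling and preserves the group of boundary twists, it induces an automorphism of $\hG_{[I]}$. Other choices change this automorphism by conjugation by an element of $\hG_I$. We call every such conjugate a \emph{representative} of $F$. Representatives have the following standard properties.
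\begin{enumerate}
\item[(R1)] They preserve underlying permutations.
\item[(R2)] Let $J\subset I$ with $|J|\geq4$. On the stabiliser of $J$, forgetting the points of $I\setminus J$ intertwines any representative for $I$ with a representative for $J$.
\item[(R3)] If $|I|=4$ and $x,y$ are the twists along two curves meeting twice, then some representative sends $x$ to $x^\lambda$ and $y$ to $f(x,y)^{-1}y^\lambda f(x,y)$.
\end{enumerate}
Indeed, (R1) holds by construction, and (R3) follows from the formula for $H_F(\alpha)$. For (R2), choose the root in $J$. Deleting a strand commutes with $H_F$ on the generators, because $f(x,1)=f(1,y)=1$.

When $|I|=4$, each double transposition is realised by a M\"obius involution which centralises $\Gamma_I$. Since $\hG_I\cong\hF$ is torsion-free, this is the only involution of $\hG_{[I]}$ with that permutation. By (R1), every representative fixes it.

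\subsection{The centraliser of an involution}
Let $C=\mathbb P^1\setminus\{0,\pm1,\infty\}$, with base point $\zeta_0=\sqrt2-1$, and let $\Pi$ be its profinite fundamental group. Set
\[
I_4=\{\pm1,\pm\zeta_0\},\qquad I_5=I_4\cup\{\infty\},\qquad I_6=I_5\cup\{0\}.
\]
The involution $\iota(\zeta)=-\zeta$ preserves each of these sets. Define
\[
j\colon C\longrightarrow\mathcal M_{0,I_6},\qquad j(\zeta)=(0,\infty,1,-1,\zeta,-\zeta).
\]
Its image is fixed by $\iota$, so $j_*\Pi$ centralises $\iota$. In a suitable cross-ratio coordinate, the composite of $j$ with the projection to $\mathcal M_{0,I_4}=\mathbb P^1\setminus\{0,1,\infty\}$ is
\[
q(\zeta)=\Bigl(\frac{1-\zeta}{1+\zeta}\Bigr)^2.
\]
This is a connected unramified double cover, with deck transformation $\zeta\mapsto1/\zeta$.

\begin{lemma}\label{lem:centraliser}
Let $Z_n$ be the centraliser of $\iota$ in $\hG_{I_n}$.
\begin{enumerate}
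\item[(a)] The forgetful maps $Z_6\to Z_5\to\hG_{I_4}$ are injective.
\item[(b)] The map $j_*\colon\Pi\to Z_6$ is an isomorphism.
\item[(c)] Every involution of $\hG_{[I_6]}$ with the same permutation as $\iota$ is conjugate to $\iota$ under $\hG_{I_6}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $n=5,6$, the kernel $K_n$ of the surjection $\hG_{I_n}\to\hG_{I_{n-1}}$ is the profinite fundamental group of $\mathbb P^1\setminus I_{n-1}$. Here the Birman sequence remains exact after completion because this free profinite group has trivial centre.

The group $K_n\rtimes\langle\iota\rangle$ is the profinite orbifold fundamental group of $(\mathbb P^1\setminus I_{n-1})/\iota$. For $n=5$, this orbifold is a sphere with two punctures and two cone points, the images of $0$ and $\infty$. For $n=6$, it has three punctures and one cone point. Thus
\[
K_5\rtimes\langle\iota\rangle\cong(\Z/2*\Z/2*\Z)^\wedge,\qquad
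K_6\rtimes\langle\iota\rangle\cong(\Z/2*\Z*\Z)^\wedge,
\]
and in both cases $\iota$ generates a free factor. By the Herfort--Ribes theorem, $\iota$ has trivial centraliser in $K_n$. This proves (a). The same theorem shows that the involutions in $K_n\iota$ form two $K_n$-conjugacy classes when $n=5$, and one when $n=6$.

The two classes for $n=5$ correspond to the two fixed points of $\iota$. Conjugation by $\hG_{I_5}$ permutes them through an action of $\hG_{I_4}$, which is the monodromy of these fixed points. This action is transitive. Indeed, a path in $C$ from $\zeta_0$ to $1/\zeta_0$ gives a loop in $\mathcal M_{0,I_4}$. The loop is closed up by the transformation $\zeta\mapsto1/\zeta$, which exchanges $0$ and $\infty$.

The image of $Z_6$ in $\hG_{I_4}$ fixes the class of $\iota$, so it has index at least two. It contains $q_*\Pi$, which has index two. Together with (a) and the injectivity of $q_*$, this proves (b).

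For (c), the image of the given involution in $\hG_{[I_4]}$ is $\iota$. Its image in $\hG_{[I_5]}$ therefore lies in $K_5\iota$, and by transitivity it is conjugate to $\iota$ under $\hG_{I_5}$. After conjugating by a lift, we may assume that the involution lies in $K_6\iota$. There is only one class of involutions there.
\end{proof}

The involution $w(\zeta)=(1-\zeta)/(1+\zeta)$ fixes $\zeta_0$. It exchanges $0$ with $1$ and $\infty$ with $-1$, so it induces an automorphism $w_*$ of $\Pi$.

\begin{prop}\label{prop:psi}
There is an endomorphism $\psi$ of $\Pi$ with the following properties.
\begin{enumerate}
\item[(a)] We have $q_*\circ\psi=\phi_4\circ q_*$ for some representative $\phi_4$ of $F$ for $I_4$.
\item[(b)] We have $\psi\circ w_*=\inn(\gamma)\circ w_*\circ\psi$ for some $\gamma\in\Pi$.
\end{enumerate}
\end{prop}

\begin{proof}
By (R1) and Lemma~\ref{lem:centraliser}(c), some representative $\phi_6$ for $I_6$ fixes $\iota$. It preserves $Z_6=j_*\Pi$, and we let $\psi$ be its restriction. Forgetting $0$ and $\infty$ gives (a), by (R2).

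Now forget $-\zeta_0$ instead, leaving $J=\{0,\infty,1,-1,\zeta_0\}$. The map $j$ becomes the inclusion of a fibre of $\mathcal M_{0,J}\to\mathcal M_{0,J\setminus\{\zeta_0\}}$. It identifies $\Pi$ with the kernel of the map which forgets $\zeta_0$. By (R2), $\psi$ is the restriction to this kernel of a representative $\phi_J$.

The transformation $w$ defines an element of $\Gamma_{[J]}$, which acts on $\Pi$ by conjugation as $w_*$. After forgetting $\zeta_0$, it becomes an involution inducing a double transposition of four points. This is fixed by every representative. Hence $\phi_J(w)=\gamma w$ with $\gamma\in\Pi$, and (b) follows.
\end{proof}

\subsection{Proof of the relations}

\begin{proof}[Proof of Theorem~\ref{thm:NS}]
\emph{Relation \eqref{eq:III}.}
Identify $\Br_4/\langle\Delta^2\rangle$ with the stabiliser of $\infty$ in $\Gamma_{[I_5]}$, placing the strands at $-1,-\zeta_0,\zeta_0,1$. Then $\Delta=\iota$. Both sides of \eqref{eq:III} are pure, and the left-hand side commutes with $\Delta$.

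Put $P=f(\sigma_1^2,\sigma_2^2)f(\sigma_3^2,z)$. The pentagon \eqref{eq:pentagon} says that $f(z,z')P=\Delta P\Delta^{-1}$. Multiplying on the left by $\mathsf g(z',z)$ gives
\[
\mathsf g(z,z')P=\Delta\,\mathsf g(z,z')P\,\Delta^{-1}.
\]
Thus both sides of \eqref{eq:III} lie in $Z_5$. By Lemma~\ref{lem:centraliser}(a), it suffices to compare them after forgetting $\infty$. This kills $z$ and $z'$, so the right-hand side becomes $f(\sigma_1^2,\sigma_2^2)$. It sends $\sigma_1^{-1}\sigma_3$ to one of the M\"obius involutions which centralise $\Gamma_{I_4}$. Since $\sigma_1\sigma_3=\sigma_1^2\cdot\sigma_1^{-1}\sigma_3$, the left-hand side also becomes $f(\sigma_1^2,\sigma_2^2)$.

\smallskip
\emph{Relation \eqref{eq:IV}, up to the exponent.}
Let $V$ be the group of transformations $\zeta\mapsto\pm\zeta^{\pm1}$. The orbifold $C/V$ is a sphere with two punctures and one cone point of order two. Its fundamental group at $\zeta_0$ is
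\[
B=\langle s,t\mid(st)^2\rangle=A/\langle(st)^2\rangle.
\]
Here $s$ and $t$ encircle the images of $1$ and $0$, respectively, and are joined to $\zeta_0$ along the interval $(0,1)$. We orient them in the sense which corresponds to positive twists in $\mathcal M_{0,4}$. The map $w$ normalises $V$ and reverses this interval, so $w_*$ extends to the automorphism of $\widehat B$ exchanging $s$ and $t$.

The covers $C\to\mathcal M_{0,I_4}\to C/V$ give inclusions $\Pi\subset\hG_{I_4}\subset\widehat B$, with $s^2,t^2\in\Pi$. The map $q$ sends $(0,1)$ homeomorphically to itself. In $\Gamma_{I_4}$, the elements $s$ and $t^2$ are the loops around the two ends of this interval. They are therefore twists along two curves meeting twice.

Write $\sim$ for simultaneous conjugacy of pairs in $\widehat B$. By Proposition~\ref{prop:psi}(a) and (R3),
\begin{equation}\label{eq:pair}
\bigl(\psi(s^2),\psi(t^2)\bigr)\sim\bigl(s^{2\lambda},\ f(s,t^2)^{-1}t^{2\lambda}f(s,t^2)\bigr).
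\end{equation}
Proposition~\ref{prop:psi}(b), followed by \eqref{eq:pair}, gives
\begin{align*}
\bigl(\psi(s^2),\psi(t^2)\bigr)
&\sim\bigl(w_*\psi(t^2),\,w_*\psi(s^2)\bigr)\\
&\sim\bigl(f(t,s^2)^{-1}s^{2\lambda}f(t,s^2),\ t^{2\lambda}\bigr)\\
&\sim\bigl(s^{2\lambda},\ f(s^2,t)^{-1}t^{2\lambda}f(s^2,t)\bigr).
\end{align*}
Since $B=\langle s\rangle*\langle st\rangle=\langle t\rangle*\langle st\rangle$, the centralisers of $s^{2\lambda}$ and $t^{2\lambda}$ in $\widehat B$ are $\overline{\langle s\rangle}$ and $\overline{\langle t\rangle}$. Comparing the two expressions for the pair, we find that
\[
f(s,t^2)\in\overline{\langle t\rangle}\,f(s^2,t)\,\overline{\langle s\rangle}\qquad\text{in }\widehat B.
\]
In $\widehat A$ the same holds up to a power of $(st)^2$. Abelianising relates the three exponents, and gives
\begin{equation}\label{eq:kappa}
f(s,t^2)=t^{2\kappa}f(s^2,t)\,s^{2\kappa}(st)^{-2\kappa}\qquad\text{for some }\kappa\in\hZ.
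\end{equation}

\smallskip
\emph{The exponent.}
The element $f$ lies in the index-two subgroup of $\hF$ freely generated by $x^2$, $y$ and $xyx^{-1}$. As $f$ is in the commutator subgroup of $\hF$, its class in the abelianisation of this subgroup is $n([y]-[xyx^{-1}])$ for some $n\in\hZ$.

Evaluate \eqref{eq:III} in the abelianisation of the pure subgroup. This is generated by the six classes $[x_{ij}]$, with the single relation that their sum is zero. The left-hand side gives $n([x_{23}]-[x_{14}])$. The right-hand side gives $\rho([z]+[z'])=\rho([x_{23}]-[x_{14}])$. Hence $n=\rho$.

Finally, put $s=\sigma_1$ and $t=\sigma_2^2$ in \eqref{eq:kappa}, so that $(st)^2=z$, and abelianise the pure braid group on three strands. The left-hand side gives $2\rho([x_{23}]-[x_{13}])$, and the right-hand side gives $\kappa([x_{23}]-[x_{13}])$. Thus $\kappa=2\rho$.
\end{proof}

\section{Extension to higher genus}\label{sec:extension}

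We now extend endomorphisms from genus zero, one type at a time. An \emph{extension} of $H\in\End_0(\hM_{\leq0})$ to further types consists of object-fixing functors $\M(g,I)\to\hM(g,I)$ which commute with relabelling and with all gluing operations among the types considered.

Section~\ref{subsec:markings} reduces the problem to the types $(1,1)$ and $(1,2)$. This reduction is Grothendieck's two-level principle, of which other forms are proved in \cite{HLS,BK,BR}. The two remaining types are treated in Section~\ref{subsec:genus1}.

\subsection{Markings and the curve complex}\label{subsec:markings}
Fix a surface $\Sigma$ of type $(g,I)$ with $g\geq1$, and let $\Gamma$ be its mapping class group relative to the boundary. A \emph{marking} is a graph $G_m$ together with an isotopy class of diffeomorphisms $m\colon\Sigma_{G_m}\to\Sigma$ respecting the orientation and the boundary. Let $X$ be the set of markings.

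A \emph{cocycle} on a subset of $X$ assigns to each pair $m,m'$ a morphism $H(m',m)\colon G_m\to G_{m'}$ in $\hM$, in such a way that
\[
H(m'',m')H(m',m)=H(m'',m).
\]
An object-fixing functor $H\colon\M(g,I)\to\hM(g,I)$ is the same as a $\Gamma$-invariant cocycle on $X$, through the formula $H(m',m)=H(m'^{-1}m)$.

A \emph{curve} will mean an isotopy class of essential nonperipheral simple closed curves. Let $X_c$ be the set of markings whose pants decomposition contains the curve $c$. Suppose that $H$ has been extended to the types obtained by cutting $\Sigma$ along one or more disjoint curves.

For $m,m'\in X_c$, the morphism $m'^{-1}m$ is glued from morphisms of the pieces obtained by cutting along $c$. These are unique up to powers of $t_it_j^{-1}$, where $i,j$ label the two new boundary circles \cite[Theorem~3.18]{FM}. Apply $H$ to the pieces and glue again. By \eqref{eq:twists}, the result $H_c(m',m)$ is independent of the choices.

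This defines a cocycle $H_c$ on $X_c$, naturally with respect to diffeomorphisms and relabellings. If $X_c\cap X_{c'}$ is nonempty, then $c$ and $c'$ are disjoint. Cutting along both shows that $H_c=H_{c'}$ on the intersection.

A functor on $\M(g,I)$ commutes with gluing exactly when its cocycle restricts to $H_c$ on every $X_c$. This includes gluing with an annulus, since every boundary twist of $\Sigma$ comes from a boundary twist of a piece.

\begin{lemma}\label{lem:twolevel}
If the curve complex of $\Sigma$ is connected, then $H$ has at most one extension to the type $(g,I)$, and any cocycle on $X$ restricting to all the $H_c$ defines one. If the curve complex is simply connected, then such a cocycle exists.
\end{lemma}

\begin{proof}
Let $Y$ be the simplicial complex with vertex set $X$ whose simplices are the finite subsets contained in some $X_c$. The cocycles $H_c$ define a functor on the edge-path groupoid of $Y$.

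The full simplices on the sets $X_c$ cover $Y$. An intersection of finitely many of them is a full simplex when the curves are pairwise disjoint, and is empty otherwise. By the nerve theorem, $Y$ is homotopy equivalent to the curve complex.

If $Y$ is connected, the $H_c$ have at most one common extension to a cocycle on $X$. By naturality and uniqueness, such a cocycle is $\Gamma$-invariant and compatible with relabelling. If $Y$ is simply connected, composition along any edge path defines the extension.
\end{proof}

Harer \cite{Har} proved that the curve complex of type $(g,n)$ is $(2g+n-4)$-connected when $g,n\geq1$. It is therefore connected in type $(1,2)$, and simply connected in all types of positive genus other than $(1,1)$ and $(1,2)$.

\subsection{Genus one}\label{subsec:genus1}
Fix $F\in\GT$ and put $H=H_F$. Contract the legs $1$ and $2$ of the source and target of $\alpha$, obtaining graphs
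\[
T=\xi_{12}\bigl((12)3\bigr),\qquad N=\xi_{12}\bigl(1(23)\bigr)
\]
of type $(1,2)$. Identify their surfaces with a single surface $\Sigma$ by means of $\xi_{12}\alpha$, and let $m_T,m_N$ be the resulting markings.

We use the same letter for a curve and its twist. Let $a$ be the circle created by the contraction. Let $e$ and $a'$ be the other edge circles of $T$ and $N$, respectively. The seam from leg $1$ to leg $2$ closes up to a curve $b$, which meets each of $a$ and $a'$ once. The curve $e$ bounds a one-holed torus containing $a$ and $b$.

The Birman--Hilden isomorphism and the chain relations \cite[Chapters~4 and~9]{FM} give
\[
\Gamma=\Br_4\times\langle t_0\rangle,\qquad
(\sigma_1,\sigma_2,\sigma_3)=(a,b,a'),\qquad
e=z^2,\qquad t_0t_3=\Delta^2.
\]
The mapping class group of the one-holed torus is $\Br_3=\langle a,b\rangle$, and there is only one graph of type $(1,1)$.

The stabiliser of $a$ in $\Br_3$ is $\langle a,z\rangle\cong\Z^2$. In $\Gamma$, the subgroup preserving the two sides of $a$ comes from the four-holed sphere, and $z$ exchanges the sides. The stabiliser of $a$ in $\Gamma$ is therefore generated by $a,a',z,t_0,t_3$.

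For nonseparating $c$, the cocycles $H_c$ depend only on genus zero. The formula for $H(\alpha)$ gives
\[
H_a(m_N,m_T)=u,\qquad\text{where }u=f(z^2,a').
\]

\begin{lemma}\label{lem:prescribed}
An extension of $H$ to type $(1,1)$ is the same as an endomorphism of $\hB_3$ sending $a$ to $a^\lambda$ and $z$ to $z^\lambda$. In type $(1,2)$, we have
\[
H_a(m_N,\gamma m_N)=\gamma^\lambda\quad\text{for }\gamma=a,\,a',\,t_0,\,t_3,\,\Delta,
\qquad
H_a(m_N,zm_N)=uz^\lambda u^{-1}.
\]
\end{lemma}

\begin{proof}
In type $(1,1)$ all curves lie in one orbit, so the only condition concerns the stabiliser of $a$. The contracted flip $\xi_{12}\delta$ lies in this stabiliser, and by \eqref{eq:flip} its square is $a^2e=(az)^2$. Hence $\xi_{12}\delta=az$. Its prescribed image is $az(a^2e)^\nu=(az)^\lambda$, which proves the first statement.

The same calculation gives $H_a(m_T,zm_T)=z^\lambda$ in type $(1,2)$. The formula for $z$ follows by the cocycle identity. The formulas for the four twists follow from \eqref{eq:twists}.

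To treat $\Delta$, glue the flips of the two pairs of pants of $N$. Reversing both cyclic orders of $N$ gives $N$ again, with its two edges exchanged. We thus obtain an element $D\in\Gamma$ which exchanges $a$ and $a'$ and satisfies $D^2=t_0t_3(aa')^2$. Its prescribed image is $D(D^2)^\nu=D^\lambda$.

The half twists on the two sides of each edge combine to a full twist. Hence $D(aa')^{-1}$ preserves the unique closed seam $b$. It therefore induces the same conjugation on $\Gamma$ as $\Delta$, and the two differ by a central element. Both have square $t_0t_3$ and $\Gamma$ is torsion-free, so $\Delta=D(aa')^{-1}$. Since $D$ commutes with $aa'$, the prescribed image of $\Delta$ is $\Delta^\lambda$.
\end{proof}

\begin{prop}\label{prop:existence}
The map $H_F$ extends to the types $(1,1)$ and $(1,2)$. In type $(1,1)$ the extension is $\inn(a^{-8\rho})\circ\phi$.
\end{prop}

\begin{proof}
By \eqref{eq:phi} and Lemma~\ref{lem:prescribed}, the stated formula defines an extension to type $(1,1)$.

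In $\Br_4$ we have $\Delta^2=z\,a'ba^2ba'$ and $z=a^2\,ba^2b$. Since $a$ commutes with $z$ and $a'$, it follows that $(za')^2=\Delta^2a^2$. This element commutes with $z$ and $a'$, so we may substitute $s=z$ and $t=a'$ in \eqref{eq:IV}. The result is
\begin{equation}\label{eq:key}
f(z,a'^2)=a'^{\,4\rho}\,u\,z^{4\rho}a^{-4\rho}\Delta^{-4\rho}.
\end{equation}
Define an endomorphism $\Phi$ of $\hG=\hB_4\times\hZ$ by $\Phi(t_0)=t_0^\lambda$ and, on $\hB_4$, by
\begin{equation}\label{eq:Phi}
\Phi=\inn\bigl((aa')^{-4\rho}\bigr)\circ\phi'=\inn\bigl(u\,a^{-8\rho}z^{4\rho}\bigr)\circ\phi.
\end{equation}
The two expressions agree by \eqref{eq:phiprime} and \eqref{eq:key}. The first shows that $\Phi$ raises $a$, $a'$ and $\Delta$, and hence also $t_3$, to the power $\lambda$. The second shows that $\Phi(z)=uz^\lambda u^{-1}$. By Lemma~\ref{lem:prescribed},
\begin{equation}\label{eq:agree}
\Phi(\gamma)=H_a(m_N,\gamma m_N)\qquad\text{if $\gamma$ fixes $a$ or $\gamma=\Delta$.}
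\end{equation}

For $m\in X_a$, set $\eta(m)=H_a(m_N,m)$. We claim that
\begin{equation}\label{eq:eta}
\eta(\gamma m)=\Phi(\gamma)\eta(m)\qquad\text{whenever }m,\gamma m\in X_a.
\end{equation}
If $\gamma$ fixes $a$, this follows from \eqref{eq:agree} and naturality. If $\gamma=\Delta$, then $m\in X_a\cap X_{a'}$, and
\[
\eta(\Delta m)=H_a(m_N,\Delta m_N)H_a(\Delta m_N,\Delta m)=\Phi(\Delta)H_{a'}(m_N,m)=\Phi(\Delta)\eta(m).
\]
In any remaining case, $\gamma^{-1}a$ is a nonseparating curve disjoint from $a$ and different from it. The stabiliser of $a$ acts transitively on such curves. Thus $\gamma=\gamma_1\Delta\gamma_2$ with $\gamma_1,\gamma_2$ fixing $a$, and \eqref{eq:eta} follows from the first two cases.

Every pants decomposition of $\Sigma$ contains a nonseparating curve, so every $\Gamma$-orbit in $X$ meets $X_a$. By \eqref{eq:eta}, $\eta$ extends uniquely to $X$ so that $\eta(\gamma m)=\Phi(\gamma)\eta(m)$ always holds. Then
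\[
H(m',m)=\eta(m')^{-1}\eta(m)
\]
is a $\Gamma$-invariant cocycle. It restricts to $H_a$, and hence to $H_c$ for every nonseparating $c$.

All separating curves lie in the orbit of $e$, so it remains to compare $H$ with $H_e$. For $\gamma\in\Br_3$, the second expression in \eqref{eq:Phi} gives
\[
H(m_T,\gamma m_T)=u^{-1}\Phi(\gamma)u=a^{-8\rho}\phi(\gamma)a^{8\rho}=H_e(m_T,\gamma m_T).
\]
On $X_e\cap X_a$ we have $H=H_a=H_e$. Every element of $X_e$ has the form $\gamma m$ with $\gamma\in\Br_3$ and $m\in X_e\cap X_a$. Both cocycles are invariant under $\Br_3$, so they agree on $X_e$. Lemma~\ref{lem:twolevel} completes the proof.
\end{proof}

Lemma~\ref{lem:prescribed} allows many extensions to type $(1,1)$ alone, since we may conjugate by any power of $a$. The type $(1,2)$ removes all such freedom. An analogous uniqueness statement for modular functors is due to Brochier and Woike \cite{BW}.

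\begin{prop}\label{prop:uniqueness}
The map $H_F$ has only one extension to the pair of types $(1,1)$ and $(1,2)$.
\end{prop}

\begin{proof}
Given an extension $H$, let $\Phi$ be the induced endomorphism of $\hG$ at the object $N$. Compatibility with gluing along $e$ gives $\Phi(b)=uH(b)u^{-1}$, where $H(b)\in\hB_3$ is the value in type $(1,1)$.

The element $b$ commutes with $\Delta$, and $\Phi(\Delta)=\Delta^\lambda$ differs from $\Delta$ by a central element. Thus $\Phi(b)$ lies in the group
\[
K=\{\gamma\in u\hB_3u^{-1}\mid\gamma\Delta=\Delta\gamma\}.
\]
Its exponent sum is $\lambda$, because $b$ is conjugate to $a$ in $\Br_3$. We show that the exponent sum is injective on $K$.

Let $\gamma=u\gamma_0u^{-1}\in K$ have exponent sum zero. The braid $u=f(z^2,a')$ is pure, since $z$ is pure and $f(1,y)=1$. The permutation of $\gamma$ therefore fixes $4$. It also commutes with $(14)(23)$ and is even, so it is trivial.

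Now $\gamma=\Delta\gamma\Delta^{-1}$ is conjugate, by a pure braid, to a pure braid on the strands $2,3,4$. Deleting the fourth strand shows that $\gamma_0$ is conjugate in $\hB_3$ to $b^{2l}$ for some $l\in\hZ$. Its exponent sum is zero, so $l=0$ and $\gamma=1$.

Hence $\Phi(b)$ is determined by $F$. Since $\hB_3\to\hB_4$ is injective, so is $H(b)$, and with it the extension to type $(1,1)$. The extension to type $(1,2)$ is then unique by Lemma~\ref{lem:twolevel}.
\end{proof}

\begin{thm}\label{thm:strict}
For every $0\leq h\leq\infty$, restriction is an isomorphism
\[
\End_0(\hM_{\leq h})\cong\End_0(\hM_{\leq0})\cong\hZ\rtimes\GT.
\]
\end{thm}

\begin{proof}
The automorphisms $\varepsilon^k$ are defined in every genus. By Proposition~\ref{prop:genus0}, it therefore suffices to show that each $H_F$ has exactly one extension when $h\geq1$. Propositions~\ref{prop:existence} and~\ref{prop:uniqueness} treat the types $(1,1)$ and $(1,2)$.

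For the other types of positive genus, we argue by induction on $3g-3+n$. Cutting along a curve lowers this number and does not raise the genus. By Harer's theorem the curve complex is simply connected, so Lemma~\ref{lem:twolevel} gives a unique extension at each step.
\end{proof}

\section{Homotopy automorphisms of the surface operad}\label{sec:main}

We now combine the strict calculation with the comparison of Section~\ref{sec:operad}.

\begin{thm}\label{thm:main}
For every $0\leq h\leq\infty$, restriction
\[
\REnd(\hM_{\leq h})\longrightarrow\REnd(\hM_{\leq0})
\]
is a weak equivalence. These spaces have contractible components, and $(F,k)\mapsto\varepsilon^k\circ H_F$ induces an isomorphism of monoids
\[
\GT\times\Z/2\cong\pi_0\REnd(\hM_{\leq h}).
\]
\end{thm}

\begin{proof}
By Proposition~\ref{prop:strict} and Theorem~\ref{thm:strict}, each space is the homotopy quotient of $\hZ\rtimes\GT$ by $\hZ$, where $l$ acts by $(k,F)\mapsto(k+2l,F)$. These identifications are compatible with restriction. The action is free because $\hZ$ is torsion-free, so the homotopy quotient is the discrete group $(\hZ/2\hZ)\rtimes\GT$. Since $\lambda$ is odd, this is a direct product.
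\end{proof}

The action obeys the lego rules. On every surface, $F$ raises the twists along the pants curves to the power $\lambda$ and multiplies each associativity move by $f$. On every one-holed torus it acts by
\[
a\longmapsto a^\lambda,\qquad
b\longmapsto a^{-8\rho}f(b^2,a^2)\,b^\lambda f(a^2,b^2)\,a^{8\rho}.
\]
Taking $h=0$ gives the following form of the main theorem of \cite{RS}.

\begin{cor}
The derived automorphism space of the profinite cyclic $\infty$-operad $\mathrm N\widehat{\PaRB}{}^{\mathrm{cyc}}$ is equivalent to the discrete group $\GT\times\Z/2$.
\end{cor}

\begin{remark}\label{rem:correction}
In ribbon-braid notation, $\varepsilon$ fixes the twist and the braiding, and
\[
\varepsilon(\alpha)=\alpha\cdot x_{23}\,x_{12}^{-1}\,t_3\,t_1^{-1}.
\]
It is an object-fixing cyclic automorphism which changes the framings, so it is not of the form $H_F$. It is missing from the classification in \cite[Theorem~5.5]{RS}, and this accounts for the difference between our answer and \cite[Corollary~5.9]{RS}. Moreover, $\varepsilon^2$ is homotopic to the identity without being equal to it. Object-fixing representatives of homotopy classes are therefore not unique, contrary to what is stated in \cite{RS,BR}. The construction of the actions in those papers is not affected.

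If the cyclic structure is forgotten, the component of a homotopy at $\mu$ need not be invariant under rotation. The choice $t_0$ then gives a homotopy from the identity to $\varepsilon$. After rationalisation, we may take $l=1/2$ in Proposition~\ref{prop:strict}. Thus the extra class is consistent with the group of homotopy automorphisms found in \cite{BHR}, and with the rational results of Willwacher recalled in \cite[Section~7.2]{RS}.
\end{remark}

\begin{remark}
Theorem~\ref{thm:main} concerns profinite groupoids, that is, the \'etale homotopy $1$-types of the moduli stacks. We make no claim about their full \'etale homotopy types in large genus, where it is not known whether mapping class groups are good in the sense of Serre. Nor do we decide whether $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)=\GT$. The theorem does show that compatibility with gluing in higher genus cannot distinguish these two groups.
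\end{remark}

\end{document}
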